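# Correlation inequalities and critical extinction in attractive particle systems with migration

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study attractive, translation-invariant particle systems of finite range on $\mathbb Z^d$ in which individuals are born, die and migrate, singly or in flocks. Migration destroys Harris's correlation inequality, on which the Bezuidenhout–Grimmett–Gray theory of the critical point rests. We show that the inequality persists for decreasing events in the form $P(A\cap B)\ge(P(A)P(B))^p$, with $p$ independent of volume and time. Its functional version holds if and only if every flock that can move can also die.

Under this condition, positive death rates and an irreducibility hypothesis, we prove that survival from a finite population is equivalent to a finite-volume condition. Hence the survival probability is continuous in the rates, and critical systems die out, in every dimension. No symmetry, duality or monotone graphical representation is assumed. The results apply to metapopulations with deaths during migration and to sexual reproduction with stirring. For the contact process with stirring we also obtain continuity of the equilibrium density and complete convergence at all parameter values.

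## 1. Introduction

Attractiveness gives a population model its phase diagram. If the evolution preserves the order of configurations and is monotone in a parameter, a single critical value separates survival from extinction. For spin systems the property can be read off from the flip rates [15, Chapter III]. When individuals move it is harder to recognise. Criteria were found by Gobron and Saada [10, 11], by Borrello [3], and by Gouet, López and Sanz [12], who allow a flock to gain or lose members on its way. In [4] and [12] these criteria are applied to metapopulations with an Allee effect, and they lead to parameter ranges of survival and of extinction. Those results do not reach the boundary between the two regimes.

Without migration the boundary is well understood. Bezuidenhout and Grimmett [2] proved that a surviving contact process dominates supercritical oriented percolation, and deduced that the critical process dies out. Bezuidenhout and Gray [1] extended this to attractive spin systems. Both proofs use positive correlations. By a theorem of Harris [13], an attractive process preserves positive correlations only if each of its jumps goes up or down in the order. A migration does neither.

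This obstacle remains visible in recent work. Durrett [8] treats the $k$-creation process without stirring, and notes that Harris's theorem forces the stirring rate to be zero. Marchand, Marcovici and Siest [16] prove a shape theorem for the contact process with stirring when the birth rate is large. For additive systems, Campailla and Swart [5] establish sharpness and the equivalence of finite and infinite survival. To our knowledge, extinction at the critical point was not known even for the contact process with stirring.

The aim of this paper is to extend the theory of [1, 2] to systems with migration. There are two new ingredients.

The first is a substitute for Harris's theorem. A migration can correlate two decreasing events negatively, but the death of the same flock correlates them positively. If the product of the two conditional probabilities is raised to a power $p$, the first effect is of order $p$ and the second is of order $p^2$. For large $p$ this gives a correlation inequality, however fast the migration is. We also determine exactly which rates admit such an inequality.

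The second is a way of choosing the blocks without any symmetry. We enlarge a convex body in space-time, one point at a time, until it is spanned by displacements that the process achieves with high probability.

Several ideas are borrowed. The semigroup argument follows the usual proof of Harris's theorem [15, Chapter II], and the form of the inequality recalls reverse hypercontractivity [18]. Seeds, steering and the square-root trick are used as in [2]. Fertile configurations and linear changes of space-time coordinates appear in [1]. Martineau and Tassion [17] also fit the blocks to the process when symmetry is lacking.

Section 2 states the results. Section 3 proves the correlation inequality. Section 4 derives the finite-volume condition from survival, and Section 5 proves the converse. Section 6 contains the examples.

### 1.1. Notation and preliminaries

Fix integers $d,N,R\ge1$, and put $W=\{0,\dots,N\}$ and $\Omega=W^{\mathbb Z^d}$. The population of $\eta$ is $\#\eta=\sum_x\eta(x)$, and $\eta$ is *finite* if $\#\eta<\infty$. We write $|\cdot|$ for the maximum norm, and set
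$$B_r=\{x\in\mathbb Z^d:|x|\le r\},\qquad m_R=(2R+1)^d,\qquad Q=[-1,1]^{d+1}.$$
The last coordinate of $y\in\mathbb R^{d+1}$ is its time, denoted $t(y)$. A vector is *horizontal* if its time is zero, and *vertical* if its other coordinates are zero.

A system is given by rates $c(\alpha,\beta)\ge0$, not all zero, indexed by pairs of distinct patterns $\alpha,\beta\in W^{B_R}$. For every $x$, the pattern $\alpha$ seen in $x+B_R$ is replaced by $\beta$ at rate $c(\alpha,\beta)$. We assume that $c(0,\cdot)=0$, so the empty configuration is absorbing. Let $\Gamma(\eta,\xi)$ be the total rate of the jump from $\eta$ to $\xi$, and write $\eta\to\xi$ if it is positive. The generator is
$$\mathcal Lf(\eta)=\sum_\xi\Gamma(\eta,\xi)\,(f(\xi)-f(\eta)).$$

Let $c_*$ be the smallest positive entry of $c$. The number $c^*=m_R\max_\alpha\sum_\beta c(\alpha,\beta)$ bounds the total rate of the transitions whose box contains a given site.

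A transition with $\#\beta>\#\alpha$ is a *birth*, located at the centre of its box. Let $\mathcal P$ be the set of patterns from which a birth has positive rate. Patterns are extended by zero outside $B_R$. A site $x$ is *fertile* in $\eta$ if $\eta$ dominates the translate by $x$ of an element of $\mathcal P$.

Put $\sigma_n=N\mathbf 1_{B_n}$. A process has an *$n$-seed* at $(x,m)\in\mathbb Z^d\times\mathbb Z_+$ if at time $m$ it equals $N$ on $x+B_n$.

### 1.2. Existence and restriction of the processes

The rates define a Feller process $(\eta_t)$ with semigroup $\mathcal T(t)$ [15, Chapter I]. We use two standard consequences of the finite speed of propagation. Started from a fixed finite configuration, the process stays in $B_{T^2}$ up to time $T$ with probability tending to one as $T\to\infty$. Also, its law on a bounded time interval depends continuously on $c$.

The *survival probability* is
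$$\theta_c(\eta)=P_\eta(\eta_t\neq0\text{ for all }t).$$
We say that $c$ *survives* if $\theta_c(\eta)>0$ for some finite $\eta$.

For finite $\Lambda\subset\mathbb Z^d$, let $\Pi_\Lambda$ be the map that empties all sites outside $\Lambda$. The process *restricted to* $\Lambda$ applies $\Pi_\Lambda$ initially and after each transition. It is a finite Markov chain with generator $\mathcal L^\Lambda f=\mathcal L(f\circ\Pi_\Lambda)$, and we denote its semigroup by $\mathcal T^\Lambda(t)$.

For $U\subset\mathbb R^{d+1}$, put $U_m=\{x\in\mathbb Z^d:(x,m)\in U\}$. The process *restricted to* $U$ is restricted to $U_m$ during each interval $[m,m+1)$. We use this only when all the $U_m$ are finite, or when $U=\mathbb R^{d+1}$.

### 1.3. Stochastic ordering

Configurations are ordered site by site. The system is *attractive* if $\mathcal T(t)$ preserves increasing functions. Let $\mathcal A$ be the set of attractive rates, with the Euclidean topology. For $c\in\mathcal A$, the process started from the full configuration converges in law to the upper invariant measure $\bar\nu_c$.

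A *pruning inside* $U$ is a process $(\zeta_m)$ obtained as follows. At each integer time $m$, depending on the past, we choose a finite set $\Lambda_m\subset U_m$ and remove some individuals, including all those outside $\Lambda_m$. What remains is $\zeta_m$. We then run the process restricted to $\Lambda_m$ for one unit of time.

**Lemma 1.1.** *Let $c\in\mathcal A$.*

(a) *At any time, the law of the process restricted to $\Lambda$ is stochastically increasing in the initial configuration and in $\Lambda$. This includes $\Lambda=\mathbb Z^d$.*

(b) *A pruning inside $U$ can be coupled with the process restricted to $U$, with the same initial configuration, so that it lies below that process at all integer times.*

(c) *If $\Lambda$ is a union of sets at mutual distances greater than $2R$, the process restricted to $\Lambda$ consists of independent processes restricted to these sets.*

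*Proof.* Let $S^\Lambda(t)$ be the kernel that runs the unrestricted process for time $t$ and then applies $\Pi_\Lambda$. On the finite set of configurations supported in $\Lambda$ we have $S^\Lambda(t)=I+t\mathcal L^\Lambda+o(t)$. Hence $S^\Lambda(t/k)^k\to\mathcal T^\Lambda(t)$. The kernels $S^\Lambda(t)$ are monotone in the initial configuration and in $\Lambda$, which gives (a).

Part (b) follows by using a monotone coupling at each step. For (c), no translate of $B_R$ meets two of the sets, so the generator splits as a sum. ∎

## 2. Main results

We consider three conditions on the rates.

**(L)** *Loss.* If $\eta\to\xi$ and $\xi\not\ge\eta$, then $\eta\to\xi'$ for some $\xi'\le\eta\wedge\xi$.

**(D)** *Death.* If $\eta(x)>0$, then $\eta\to\xi$ for some $\xi\le\eta$ with $\xi(x)<\eta(x)$.

**(F)** *Fertility.* For every $\alpha\in\mathcal P$ and every $n$, the process started from $\alpha$ can reach a configuration that dominates a translate of $\sigma_n$.

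For the two-site migrations of [12], condition (L) holds if, whenever $k$ individuals can leave a site together, at least $k$ can die there together. If individuals migrate one at a time, it follows from (D). Condition (F) allows isolated individuals to be sterile.

**Theorem 2.1.** *For $c\in\mathcal A$, the following statements are equivalent.*

(a) *Condition (L) holds.*

(b) *There is $p\ge1$ such that, for all $t\ge0$ and all continuous decreasing $f,g:\Omega\to[0,\infty)$,*
$$\mathcal T(t)\big((fg)^p\big)\ \ge\ \big(\mathcal T(t)f\cdot\mathcal T(t)g\big)^p. \tag{2.1}$$

*Under (L) one may take $p=1+3m_Rc^*/c_*$.*

The case $p=1$ of (2.1) is Harris's inequality.

*Proof.* That (a) implies (b) is Proposition 3.2. For the converse, suppose that (L) fails for a jump $\eta\to\xi$. Let $\Lambda$ be the set of sites within distance $2R$ of $\{x:\xi(x)\ne\eta(x)\}$. For $a>0$ put
$$f(\zeta)=1+a\mathbf 1_{\{\zeta\le\xi\text{ on }\Lambda\}},\qquad g(\zeta)=\mathbf 1_{\{\zeta\le\eta\text{ on }\Lambda\}}.$$
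Then $f(\eta)=g(\eta)=1$. Differentiating (2.1) at $t=0$ gives
$$\mathcal L\big((fg)^p\big)(\eta)\ge p\big(a\,\Gamma(\eta,\xi)+\mathcal Lg(\eta)\big).$$

A jump $\eta\to\zeta$ with $f(\zeta)g(\zeta)>1$ would change a site where $\xi<\eta$. It would therefore change only sites of $\Lambda$, and would satisfy $\zeta\le\eta\wedge\xi$. No such jump exists, so the left side is at most zero. The right side is positive for large $a$, a contradiction. ∎

We now define the finite-volume condition. Throughout, $\rho=1/(12(d+1))$.

**Definition 2.2.** The rates satisfy $\mathbf B(C,\delta)$ with *seed size* $n\ge1$ if there are points $b_0,\dots,b_k\in\mathbb Z^d\times\mathbb Z_+$, with $d\le k\le2d+1$, that have the following properties.

(i) The points $b_0,\dots,b_d$ form a basis of $\mathbb R^{d+1}$. The parallelotope
$$H=\Big\{\sum_{i=0}^d s_ib_i:\ |s_i|\le1\Big\}$$
contains $(n+2R)Q$ and all of $b_0,\dots,b_k$.

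(ii) For each $i\le k$, the process started from $\sigma_n$ and restricted to $CH$ has an $n$-seed in $b_i+\rho H$ with probability greater than $1-\delta$.

We call $b=b_0+\dots+b_k$ the *axis*. The case $k>d$ serves only to make the axis vertical for symmetric systems.

**Theorem 2.3.** *Let $c\in\mathcal A$ satisfy (L), (D) and (F). The following statements are equivalent.*

(a) *$c$ survives.*

(b) *There is $C\ge1$ such that $c$ satisfies $\mathbf B(C,\delta)$ for every $\delta>0$.*

(c) *Every $c'$ in some neighbourhood of $c$ in $\mathcal A$ survives and has $\bar\nu_{c'}\ne\delta_0$.*

*Proof.* Statement (c) contains (a), and (a) implies (b) by Proposition 4.4.

Assume (b) and let $\varepsilon\in(0,1)$. Proposition 5.2 gives $\delta>0$, depending only on $C$, $\varepsilon$ and $d$, such that every $c'\in\mathcal A$ satisfying $\mathbf B(C,\delta)$ with seed size $n$ has
$$\theta_{c'}(\sigma_n)\ge1-\varepsilon,\qquad\bar\nu_{c'}\ne\delta_0. \tag{2.2}$$
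For fixed $n$ and $b_0,\dots,b_k$, condition $\mathbf B(C,\delta)$ consists of finitely many strict inequalities for a finite chain on a bounded time interval. It therefore holds on a neighbourhood of $c$, and (c) follows. ∎

**Corollary 2.4.** *Let $c\in\mathcal A$ satisfy (L), (D) and (F). For every finite $\eta$, the function $c'\mapsto\theta_{c'}(\eta)$ on $\mathcal A$ is continuous at $c$. In particular, if $c$ is a limit of attractive rates that do not survive, then $c$ does not survive: the critical process dies out.*

*Proof.* The function is a decreasing limit of the continuous functions $P_\eta(\eta_t\ne0)$, so it is upper semicontinuous. This settles the case $\theta_c(\eta)=0$.

Otherwise fix $\varepsilon>0$, and take $n$ such that (2.2) holds near $c$. By Lemma 4.2(c), there is $m$ such that an $n$-seed appears by time $m$ with probability greater than $\theta_c(\eta)-\varepsilon$. The same is then true for $c'$ near $c$. By the Markov property and attractiveness, $\theta_{c'}(\eta)\ge(\theta_c(\eta)-\varepsilon)(1-\varepsilon)$. ∎

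**Remark 1.** Like the results of [1], these concern survival from finite populations. Under a strong Allee effect $\bar\nu_c$ can be nontrivial although every finite population dies out, and we do not claim that its density is continuous in general. Condition (L) leaves out flocks that travel together but can only die one member at a time. For spin systems, the openness theorem of [1] is stated without a hypothesis like (F).

## 3. The correlation inequality

In this section $c\in\mathcal A$ satisfies (L), and $p=1+3m_Rc^*/c_*$. Note that $p\ge2$.

**Lemma 3.1.** *For $a,b>0$, let $\Phi(a,b)=(ab)^p-1-p(a-1)-p(b-1)$.*

(a) *If $(a-1)(b-1)\ge0$, then $\Phi(a,b)\ge0$.*

(b) *If $a>1>b$, then $\Phi(a,b)\ge-\frac32p\,(a-1)^2$.*

(c) *If $a,b\ge1$, then $\Phi(a,b)\ge\frac12p(p-1)(a+b-2)^2$.*

*Proof.* Bernoulli's inequality gives $(ab)^p\ge1+\frac p2((ab)^2-1)$. Hence
$$\Phi(a,b)\ge\tfrac p2\big[(ab-1)^2+2(a-1)(b-1)\big],$$
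which proves (a).

For (b), put $x=a-1$ and $y=ab-1$, so that $b-1=(y-x)/a$. The bracket equals
$$y^2+\frac{2x(y-x)}a\ \ge\ -\frac{x^2}{a^2}-\frac{2x^2}a\ \ge\ -3x^2.$$

For (c), put $s=a+b-2$. Then $ab\ge1+s$, and $(1+s)^p\ge1+ps+\frac12p(p-1)s^2$. ∎

**Proposition 3.2.** *Inequality (2.1) holds for $\mathcal T$, and for $\mathcal T^\Lambda$ with any finite $\Lambda$.*

*Proof.* We first show that strictly positive, decreasing, local functions $u,v$ satisfy
$$\mathcal L\big((uv)^p\big)\ \ge\ p\,(uv)^p\Big(\frac{\mathcal Lu}u+\frac{\mathcal Lv}v\Big). \tag{3.1}$$
Fix $\eta$, and put $a_\xi=u(\xi)/u(\eta)$ and $b_\xi=v(\xi)/v(\eta)$. At $\eta$, inequality (3.1) reads
$$\sum_\xi\Gamma(\eta,\xi)\,\Phi(a_\xi,b_\xi)\ge0, \tag{3.2}$$
and only finitely many terms are nonzero.

Consider a jump $\eta\to\xi$ whose term is negative. By Lemma 3.1(a), one of $a_\xi,b_\xi$ is larger than one and the other is smaller than one. In particular $\xi\not\ge\eta$. Use (L) to assign to it a jump $\eta\to\xi'$ with $\xi'\le\eta\wedge\xi$. Since $u$ and $v$ are decreasing,
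$$a_{\xi'}\ge a_\xi\vee1,\qquad b_{\xi'}\ge b_\xi\vee1.$$
Put $s_{\xi'}=a_{\xi'}+b_{\xi'}-2$. Parts (b) and (c) of Lemma 3.1 give
$$\Phi(a_\xi,b_\xi)\ge-\tfrac32p\,s_{\xi'}^2,\qquad\Phi(a_{\xi'},b_{\xi'})\ge\tfrac12p(p-1)s_{\xi'}^2.$$

Every jump assigned to a given $\xi'$ changes one of the at most $m_R$ sites where $\xi'\ne\eta$. These jumps therefore have total rate at most $m_Rc^*$, whereas $\Gamma(\eta,\xi')\ge c_*$. Together with $\xi'$ they contribute at least
$$\tfrac12p\,s_{\xi'}^2\big(c_*(p-1)-3m_Rc^*\big)=0$$
to (3.2). This proves (3.1).

Applied to functions of the form $u\circ\Pi_\Lambda$, inequality (3.1) gives the same inequality for $\mathcal L^\Lambda$. Let $f,g$ be strictly positive and decreasing. The functions $u_s=\mathcal T^\Lambda(t-s)f$ and $v_s=\mathcal T^\Lambda(t-s)g$ are decreasing by Lemma 1.1(a). Hence
$$\frac d{ds}\,\mathcal T^\Lambda(s)\big((u_sv_s)^p\big)\ge0.$$
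Comparing $s=0$ with $s=t$ gives (2.1) for $\mathcal T^\Lambda$. Nonnegative functions follow by adding a small constant. Letting $\Lambda\uparrow\mathbb Z^d$ gives (2.1) for $\mathcal T$ and local functions, and uniform approximation gives it for continuous functions. ∎

**Corollary 3.3.** *Consider the process restricted to a bounded set $U$, started from a deterministic configuration and observed at integer times. Decreasing events $A,B$ of its trajectory satisfy*
$$P(A\cap B)\ge(P(A)P(B))^p.$$
*Consequently, for increasing events $E_1,\dots,E_k$ and $\delta\in(0,1)$,*
$$P(E_1\cup\dots\cup E_k)>1-\delta^{(2p)^k}\quad\Longrightarrow\quad\max_iP(E_i)>1-\delta. \tag{3.3}$$

*Proof.* Let $u_m$ and $v_m$ be the conditional probabilities of $A$ and $B$ given the configurations at times $0,\dots,m$. The one-step kernels are monotone, so $u_m$ and $v_m$ are decreasing functions of these configurations. By Proposition 3.2, $(u_mv_m)^p$ is a submartingale. Its initial value is $(P(A)P(B))^p$ and its final value is $\mathbf 1_{A\cap B}$.

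If $P(E_i^c)\ge\delta$ for every $i$, induction on $k$ gives $P(\bigcap_iE_i^c)\ge\delta^{(2p)^{k-1}}$. This proves (3.3). ∎

## 4. Construction of the blocks

In this section $c\in\mathcal A$ satisfies (L), (D) and (F), and survives.

### 4.1. Individuals and seeds

We give the individuals identities. In a transition from $\alpha$ to $\beta\le\alpha$, the victims at each site are chosen uniformly and nobody moves. In any other transition we create or remove exactly $|\#\beta-\#\alpha|$ individuals, and rearrange those in the box by some fixed rule.

The *origin* of an individual is the space-time location of the birth that created it. For an initial individual it is its position at time zero. Its *reach* is the supremum of the space-time distance from its origin during its life. In particular, the reach bounds the lifetime.

**Lemma 4.1.** *There is $\kappa>0$, depending only on $c$, with the following property. Conditionally on the history up to its creation, an individual has reach greater than $r$ with probability at most $e^{-\kappa(r-R)}$.*

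*Proof.* By (D), the individual is removed at rate at least $c_*/N$. It is moved at rate at most $c^*$, each time by at most $2R$. Let $X_t$ be its age plus its number of moves. Choose $a>0$ with $a+c^*(e^a-1)\le c_*/N$. Then $e^{aX_t}\mathbf 1_{\{\text{alive at }t\}}$ is a supermartingale. The reach is at most $R+2R\sup X_t$, where the supremum is over the life of the individual. The maximal inequality gives the claim with $\kappa=a/(2R)$. ∎

All lifetimes are thus finite. A finite population that survives has births at arbitrarily large times, and so $\mathcal P\neq\emptyset$.

**Lemma 4.2.**

(a) *For each $n$ there are $r\ge n\vee R$ and $q>0$ such that, for all $\alpha\in\mathcal P$ and $s\in[1,2]$, the process started from $\alpha$ and restricted to $B_r$ dominates a translate of $\sigma_n$ at time $s$ with probability at least $q$.*

(b) *$\theta_c(\sigma_n)\to1$ as $n\to\infty$.*

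(c) *From a finite configuration, an $n$-seed appears almost surely on the event of survival.*

*Proof.* For each of the finitely many $\alpha$, condition (F) provides a finite sequence of transitions. Take $B_r$ containing all their boxes. The probability in (a) is then positive and continuous in $s$.

By Lévy's zero-one law, $\theta_c(\eta_t)\to1$ on the event of survival. So there are finite configurations with survival probability arbitrarily close to one. Each lies below some $\sigma_n$, which gives (b).

By (a) and Lemma 1.1, a fertile site present at a stopping time $\tau$ yields an $n$-seed at time $\lfloor\tau\rfloor+2$ with conditional probability at least $q$. On survival, fertile sites are present at arbitrarily large times. This gives (c). ∎

### 4.2. Leaving a thin convex body

Call a compact convex set $K=-K\subset\mathbb R^{d+1}$ *$w$-thin* if it contains $wQ$ but does not contain $2wQ$. Such a set may be arbitrarily long in some directions. In the next proposition it is essential that $C$ does not depend on $n$, $\varepsilon$ or $K$.

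**Proposition 4.3.** *There is $C\ge1$, depending only on $c$, with the following property. Let $\varepsilon>0$ and $n\ge R$ satisfy $\theta_c(\sigma_n)>1-\varepsilon$. For all sufficiently large $w$ there is a finite set $Z\subset\mathbb Z^d\times\mathbb Z_+$ such that, for every $w$-thin $K$, the process started from $\sigma_n$ and restricted to $CK$ has an $n$-seed in $Z\setminus2K$ with probability at least $1-2\varepsilon$.*

*Proof.* **Step 1: the constants.** The configuration $\sigma_R$ dominates every element of $\mathcal P$. Hence there is a site $x_0$ such that the process started from $\sigma_R$ has an $(R+1)$-seed at $(x_0,1)$ with some probability $q_1>0$. It then has $R$-seeds at all the points $(x_0+e,1)$, $e\in B_1$.

These points span $\mathbb R^{d+1}$. So there is $\kappa_1>0$ such that every linear functional $\ell$ with $\max_Q\ell=1$ satisfies $|\ell(g)|\ge\kappa_1$ at one of them, say $g$.

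Put $k=\lceil10w/\kappa_1\rceil$. Choose $C_0$ such that $k+4\le C_0w$ and $q_1^k\ge e^{-C_0w}$ for all $w\ge1$. Set
$$C_1=\frac{2C_0(2d+2)}\kappa,\qquad C=C_1+6,\qquad T=\lceil e^{2C_0w}\rceil,\qquad Z=B_{2T^2}\times\{0,\dots,T+2\}.$$

Take $r$ and $q$ from Lemma 4.2(a), and let $w\ge r+2R+2$ be large. Let $\eta$ be the unrestricted process started from $\sigma_n$, and let $\zeta$ be the process restricted to $CK$. Couple them so that they agree until the restriction first removes an individual. Let $E$ be the event that $\zeta$ has no $n$-seed in $Z\setminus2K$. We must show that $P(E)\le2\varepsilon$.

**Step 2: many outlying births produce a seed.** Put
$$V=\big((C-1)K\setminus3K\big)\cap\big(B_{T^2+R}\times[0,T]\big).$$
Let $F_t$ be the number of sites $x$ with $(x,t)\in V$ that are fertile in $\zeta_t$. Among them we can select at least $F_t/(4r+4R+1)^d$ sites at mutual distances greater than $2r+2R$.

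Since $wQ\subset K$, all points within distance $w$ of $V$ lie in $CK\setminus2K$. Restrict the process to the boxes of radius $r$ around the selected sites. By Lemmas 1.1 and 4.2(a),
$$P\big(\zeta\text{ has no $n$-seed in }Z\setminus2K\text{ at time }\lfloor t\rfloor+2\ \big|\ \mathcal F_t\big)\le e^{-\gamma F_t},\qquad\gamma=\frac q{(4r+4R+1)^d},$$
where $(\mathcal F_t)$ is the filtration of $\zeta$.

Fix $s\in[0,2)$ and apply this bound successively at the times $s,s+2,s+4,\dots$. We obtain
$$\mathbb E\Big[\mathbf 1_E\exp\Big(\gamma\sum_{i\ge0}F_{s+2i}\Big)\Big]\le1.$$
Use $e^x\ge x$ and integrate over $s$. The occupation time $I=\int_0^TF_t\,dt$ then satisfies $\mathbb E[I\mathbf 1_E]\le2/\gamma$.

Births of $\zeta$ in $V$ occur at rate at most $c^*F_t$. Stopping when the occupation time exceeds $a$, we get, for all $a>0$ and $j\ge1$,
$$P(E,\ \zeta\text{ has more than $j$ births in }V)\le\frac2{\gamma a}+\frac{c^*a}j. \tag{4.1}$$
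Fix $a$ and then $j$ so that the right side is at most $\varepsilon/2$. This choice does not depend on $w$ or $K$.

**Step 3: the unrestricted process.** Consider the following events.

- $G_1$: $\eta$ survives.
- $G_2$: up to time $T$, $\eta$ stays in $B_{T^2}$, and all individuals created by then have reach at most $C_1w$.
- $G_3$: the individuals created in the first $j$ births of $\eta$ outside $3K$ have reach at most $w/j-R$.
- $G_4$: $\eta$ has an $n$-seed outside $2K$ by time $T$.

We claim that their intersection $G$ has probability at least $1-3\varepsilon/2$ for large $w$, uniformly in $K$.

By assumption $P(G_1)>1-\varepsilon$. The expected number of individuals created in $B_{T^2+R}$ by time $T$ is $O(T^{2d+1})$, while $e^{-\kappa C_1w}=O(T^{-2d-2})$. Lemma 4.1 and the finite speed of propagation therefore give $P(G_2)\to1$. The event $G_3$ concerns at most $jNm_R$ individuals, so $P(G_3)\to1$ as well.

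For $G_4$ we use thinness. Separating a point of $2wQ\setminus K$ from $K$ gives a linear functional $\ell$ with $\max_Q\ell=1$ and $|\ell|\le2w$ on $K$. Let $g$ be the corresponding point from Step 1.

Suppose that a fertile site is present at a stopping time. With probability at least $q$, it yields an $n$-seed at some point $y$ within two units of time. If $|\ell(y)|>4w$, this seed is outside $2K$. Otherwise, with probability at least $q_1^k$, an $R$-seed appears at $y+kg$, where $|\ell|\ge6w$. With probability at least $q$ this gives an $n$-seed within distance $w$, and hence outside $2K$. Such an attempt lasts at most $C_0w$ and succeeds with conditional probability at least $q^2e^{-C_0w}$.

On $G_1\cap G_2$, every subinterval of $[0,T]$ of length $C_1w+1$ contains a birth, and a time at which some site is fertile. Starting each attempt at the first opportunity, we complete at least
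$$J=\Big\lfloor\frac T{(C_0+C_1+1)w}\Big\rfloor$$
successive attempts by time $T$. Thus
$$P(G_1\cap G_2\cap G_4^c)\le(1-q^2e^{-C_0w})^J\longrightarrow0,$$
which proves the claim.

**Step 4: conclusion.** Suppose that $G$ occurs and that $\zeta$ has at most $j$ births in $V$. Let $\tau$ be the time of the $(j+1)$-th birth of $\eta$ outside $3K$, and consider the evolution up to time $\tau\wedge T$.

Individuals with origin in $3K$, including the initial ones, stay within distance $C_1w$ of $3K$. Every birth occurs within distance $R$ of a living individual. By induction on $i\le j$, those created in the $i$-th birth outside $3K$ stay within distance $C_1w+iw/j$ of $3K$.

Up to and including time $\tau\wedge T$, all individuals and births therefore lie in
$$3K+(C_1+2)wQ\subset(C-1)K.$$
If $(x,t)$ is in this set, then $(x,\lfloor t\rfloor)\in CK$. So the restriction has removed nobody.

If $\tau\le T$, then $\zeta$ has $j+1$ births in $V$, contrary to assumption. Hence $\zeta=\eta$ on $[0,T]$, and $G_2\cap G_4$ shows that $E$ does not occur. Together with (4.1), this gives $P(E)\le3\varepsilon/2+\varepsilon/2$. ∎

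### 4.3. Choice of the basis

**Proposition 4.4.** *With $C$ as in Proposition 4.3, condition $\mathbf B(C,\delta)$ holds for every $\delta\in(0,1)$. If the dynamics is invariant under $x\mapsto-x$, the axis can be taken vertical.*

*Proof.* For any symmetric convex body $K\subset\mathbb R^{d+1}$, a volume comparison shows that $CK$ is covered by $k_0=\lceil(1+4C/\rho)^{d+1}\rceil$ translates of $\frac\rho2K$. Choose $\varepsilon>0$ with $2\varepsilon<\delta^{(2p)^{k_0}}$. Choose $n$ by Lemma 4.2(b), and then $w\ge n+2R$ and $Z$ by Proposition 4.3.

Let $K$ be $w$-thin, and consider the process started from $\sigma_n$ and restricted to $CK$. By Proposition 4.3 and (3.3), one of the covering translates contains an $n$-seed located in $Z\setminus2K$ with probability greater than $1-\delta$. Pick any point $y$ of $Z\setminus2K$ in this translate. The translate is contained in $y+\rho K$, so
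$$P\big(\text{the process restricted to $CK$ has an $n$-seed in }y+\rho K\big)>1-\delta. \tag{4.2}$$
By Lemma 1.1, inequality (4.2) remains true if $K$ is replaced by a larger bounded set.

Start from $K=wQ$. As long as $K$ is $w$-thin, select such a point $y$ and replace $K$ by the convex hull of $K\cup\{\pm y\}$. Each step adds a new point of the finite set $Z$, so the procedure stops. The final body $K$ contains $2wQ$.

Let $Y$ be the set of selected points. Since $wQ$ lies in the interior of $K$, all extreme points of $K$ belong to $\pm Y$. Thus $K$ is the convex hull of $\pm Y$, and $Y$ spans $\mathbb R^{d+1}$.

Choose $b_0,\dots,b_d\in Y$ maximising $|\det(b_0,\dots,b_d)|$, as in Auerbach's lemma. By Cramer's rule, every point of $Y$ has coordinates in $[-1,1]$ in this basis. Hence $wQ\subset K\subset H$. Inequality (4.2) now gives $\mathbf B(C,\delta)$ with $k=d$.

In the symmetric case, select the mirror image $(-x,t)$ together with each point $y=(x,t)$. All the bodies are then mirror symmetric, so the images also satisfy (4.2). Take $b_{d+1},\dots,b_{2d+1}$ to be the images of $b_0,\dots,b_d$. ∎

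## 5. Comparison with oriented percolation

In this section we assume only that $c\in\mathcal A$ satisfies $\mathbf B(C,\delta)$ with seed size $n$. All seeds are $n$-seeds. In the proofs, distances refer to the norm $\|\cdot\|$ whose unit ball is $H$, unless stated otherwise. Put $C'=C+6d+8$.

**Lemma 5.1.** *Let $o\in\mathbb R^{d+1}$, and let $a=b+v$ with $\|v\|\le\frac12$. Starting from a seed in $o+H$, there is a pruning inside $o+C'H$ that produces a seed in $o+2a+H$ with probability at least $1-6(d+1)\delta$.*

*Proof.* A *move of type $i$* from a seed at $y$ keeps only that seed, restricts the process to $y+CH$, and waits for a seed in $y+b_i+\rho H$. It fails with probability less than $\delta$.

Let $y_0$ be the location of the initial seed. The vector $2v+o-y_0$ has coordinates in $[-2,2]$ in the basis $b_0,\dots,b_d$. For $i\le d$, let $m_i$ be $2$ plus an integer nearest to its $i$-th coordinate. For $i>d$, let $m_i=2$. Then $m_i\ge0$, $\sum_im_i\le6(d+1)$, and
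$$\Big\|y_0+\sum_im_ib_i-(o+2a)\Big\|\le\tfrac12.$$

Make $m_i$ moves of type $i$ for each $i$, in succession. Their errors add up to at most $6(d+1)\rho=\frac12$, so the last seed is in $o+2a+H$. All intermediate seeds are within distance $6d+8$ of $o$. ∎

Consider oriented bond percolation with parameter $s$ on the sites $(m,j)$ with $j\ge0$ and $m+j$ even. Its bonds go from $(m,j)$ to $(m\pm1,j+1)$. Call a site *wet* if it can be reached from $(0,0)$, and let $\pi(s)$ be the probability that infinitely many sites are wet. We use two classical facts [7]. First, $\pi(s)\to1$ as $s\to1$. Second, for $s$ close to one and every even $m$,
$$P\big((m,2j)\text{ is wet}\big)\to\pi(s)^2\qquad(j\to\infty). \tag{5.1}$$

**Proposition 5.2.** *Let $s\in(0,1)$, and let $\delta$ be sufficiently small in terms of $C$, $s$ and $d$. Then there are an integer $M\ge1$, a horizontal vector $u\ne0$, a number $r<\infty$, and a coupling of the percolation with the process started from $\sigma_n$, with the following property. If $(m,j)$ is wet and $j\ge1$, then at time $t_j=(4Mj-1)\,t(b)$ there is an individual at a site $x$ with*
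$$\big|(x,t_j)-4Mj\,b-2mM\,u\big|\le r. \tag{5.2}$$
*In particular $\theta_c(\sigma_n)\ge\pi(s)$, and $\bar\nu_c\ne\delta_0$ if $s$ is close to one.*

*Proof.* **Step 1: bricks.** Put $h=t(b)$, which is a positive integer. Since every $t(b_i)$ is nonnegative, $|t(y)|\le h\|y\|$. Also $\|b\|\le d+2$. The projection $z(y)=y-t(y)b/h$ therefore satisfies $\|z(y)\|\le(d+3)\|y\|$.

Fix a horizontal $u$ with $\|u\|=1$, and put
$$D=(d+4)(C'+1),\qquad M=\lceil2(d+3)D\rceil,\qquad\gamma=\tfrac14(1-s)^2.$$
We require that $12(d+1)M\delta\le\gamma^2$.

Define *ports* and *bricks* by
$$o(m,j)=4Mj\,b+2mM\,u,\qquad U^m=\Big\{y:\|z(y)-(2m+1)Mu\|\le\tfrac32M\Big\}.$$
The ports of $U^m$ are the points $o(m,j)$ and $o(m+1,j)$, and $j$ is their *level*. The brick contains every point within distance $D$ of a segment joining two of its ports.

At any given time, distinct bricks whose indices have the same parity are at distance at least $M$. Since $(2R+1)Q\subset H$, they are more than $2R$ apart in the maximum norm.

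Let $o$ be a port of level $j\ge1$. Every point of $o+H$ has time at least $t_j$. Call a configuration *ready for* $o$ if the process started from it at time $t_j$, and restricted to $o+DH$, has a seed in $o+H$ with probability at least $1-\gamma$. This property is increasing. It depends only on the sites in $(o+DH)_{t_j}$, and requires one of them to be occupied.

**Step 2: crossing a brick.** Let $o$ and $o'$ be ports of $U^m$ of levels $j$ and $j+1$. Suppose that the configuration at time $t_j$ is ready for $o$. We claim that the process restricted to $U^m$ is ready for $o'$ at time $t_{j+1}$ with probability at least $1-2\gamma$.

We have $o'-o=4Ma$, where $a=b+v$ and $v\in\{0,\pm u/2\}$. First restrict the process to $o+DH$ until a seed appears in $o+H$. This fails with probability at most $\gamma$, and otherwise it ends before time $t_{j+1}$. Then apply Lemma 5.1 successively $2M$ times. Given the first seed, this produces a seed in $o'+H$ with probability at least $1-\gamma^2$. The whole procedure is a pruning inside $U^m$.

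Once the first seed has appeared, the part of the procedure from time $t_{j+1}$ onwards is a pruning inside $o'+DH$. Indeed, every point $y$ that it uses is within distance $C'$ of some point $o'-\lambda a$ with $\lambda\ge0$. If $t(y)\ge t_{j+1}=t(o')-h$, then $\lambda\le C'+1$. It follows that
$$\|y-o'\|\le C'+(d+3)(C'+1)\le D.$$

Condition on the first seed. By Markov's inequality, with probability at least $1-\gamma$, the conditional probability of failure given the history at time $t_{j+1}$ is at most $\gamma$. In that case the pruned configuration is ready for $o'$, by Lemma 1.1(b). A second use of Lemma 1.1(b) proves the claim.

The same argument applies for $j=0$, starting from the seed at $o(0,0)=0$.

**Step 3: percolation.** Put $t_0=0$. During $[t_j,t_{j+1})$, restrict the process to the bricks $U^m$ with $|m|\le j$ and $m+j$ even. Declare $(0,0)$ *active*. For $j\ge1$, declare $(m,j)$ active if the configuration at time $t_j$ is ready for $o(m,j)$ or for $o(m+1,j)$.

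By Lemma 1.1(c), the bricks in use during $[t_j,t_{j+1})$ evolve independently, given the past. By Step 2, an active site makes both of its successors active with probability at least $1-4\gamma=1-(1-s)^2$. This is the probability that at least one of its two bonds is open. We can therefore couple the two models, level by level, so that every wet site is active. Readiness and Lemma 1.1(b) give (5.2), and hence $\theta_c(\sigma_n)\ge\pi(s)$.

Finally, let $s$ be close to one. By (5.1), at the times $t_{2j}$ a deterministic box of fixed size is occupied with probability bounded away from zero. The process started from the full configuration is larger and translation invariant. Its density thus stays bounded away from zero at these times, so $\bar\nu_c\neq\delta_0$. ∎

This completes the proof of Theorem 2.3.

## 6. Examples

### 6.1. Metapopulations with deaths during migration

The following model was introduced in [12, Section 5.4]. Fix integers $N\ge2$, $0\le N_A\le N$ and $1\le M_0\le N$.

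- A site with $i<N$ individuals gains one at rate $i$.
- Each individual dies at rate $\phi_A$ if its site holds at most $N_A$ individuals, and at rate $\phi$ otherwise.
- For each nearest neighbour $y$ of $x$ and each $k\ge1$ with $\eta(x)-k\ge N-M_0$, a flock of size $k$ leaves $x$ for $y$ at rate $\lambda$. Each member arrives with probability $a$ and otherwise dies, independently of the others. The move is cancelled if the survivors do not fit at $y$.

**Proposition 6.1.** *In every dimension, the survival probability from a finite configuration is continuous in $(\phi,\phi_A,\lambda,a)\in(0,\infty)^3\times(0,1)$. The survival region is open, so the population dies out on its boundary in this parameter set. Throughout the survival region there is a nontrivial invariant measure.*

*Proof.* The model is attractive by [12, Section 5.4]. Condition (D) is clear. A flock that can leave is lost entirely at a rate of at least $\lambda(1-a)^k$, which gives (L). Any occupied site can fill up, send one individual to a neighbour that is not full, and fill up again. This gives (F). Now apply Theorem 2.3 and Corollary 2.4. ∎

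The proof also applies when $M_0=1$ and $a=1$, since (L) then follows from (D). This covers models I and II of [4].

### 6.2. Spin systems with exclusion

**Proposition 6.2.** *Take an attractive, translation-invariant spin system of finite range on $\{0,1\}^{\mathbb Z^d}$, with strictly positive death rates and with the empty configuration absorbing. Add a simple exclusion dynamics whose jump kernel is translation invariant, irreducible and of finite range. The resulting system satisfies the hypotheses of Theorem 2.3 and Corollary 2.4.*

*Proof.* A sum of attractive generators is attractive, by the Trotter formula. Condition (D) is assumed. If $\xi$ arises from $\eta$ by a jump from $x$, then $\eta\wedge\xi$ arises by a death at $x$. This gives (L).

The exclusion dynamics connects any two finite configurations of equal size. After a birth from $\alpha\in\mathcal P$, we can thus move the surplus outside $B_R$, restore $\alpha$, and repeat. Once there are enough individuals, we assemble them into a box. This gives (F). ∎

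The kernel may be asymmetric and the jump rate arbitrarily large. Examples are sexual reproduction with stirring [9] and the $k$-creation process with stirring [6, 8]. In each of them, finite populations die out at the critical value for survival.

### 6.3. The contact process with stirring

Here a vacant site becomes occupied at rate $\lambda$ times its number of occupied neighbours, individuals die at rate one, and neighbouring sites exchange their contents at rate $\nu\ge0$. We identify configurations with subsets of $\mathbb Z^d$, and write $\eta^A_t$ for the process started from $A$.

**Theorem 6.3.** *In every dimension, the density of $\bar\nu$ is continuous in $(\lambda,\nu)\in(0,\infty)\times[0,\infty)$, and it vanishes at the critical birth rate. For all these parameters and every $A\subset\mathbb Z^d$, the law of $\eta_t^A$ converges weakly to*
$$\theta(A)\,\bar\nu+(1-\theta(A))\,\delta_0.$$
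*In particular, every invariant measure is a mixture of $\bar\nu$ and $\delta_0$.*

*Proof.* Conditions (L), (D) and (F) hold. We use the graphical representation of additive processes [14], under which this process is self-dual. Let $A'$ be finite, and let $\hat\eta^{A'}$ be the dual process run backwards from time $t$. If $s_1+s_2\le t$, then $\eta_t^A$ meets $A'$ exactly when an open path joins
$$\eta^A_{s_1}\times\{s_1\}\quad\text{to}\quad\hat\eta^{A'}_{s_2}\times\{t-s_2\}.$$
The three time intervals involved carry independent marks.

Duality gives $\bar\nu(\eta\cap A'\ne\emptyset)=\theta(A')$. The density of $\bar\nu$ is therefore $\theta(\{0\})$, and Corollary 2.4 proves the first assertion. For the second, by inclusion–exclusion it suffices to show that
$$P(\eta_t^A\cap A'\ne\emptyset)\to\theta(A)\theta(A'). \tag{6.1}$$
Taking $s_1=s_2=t/2$ gives the upper bound. For the lower bound we may assume that the process survives.

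Suppose first that $A$ is finite. Fix a small $\varepsilon>0$, and choose $s$ close to one with $\pi(s)^2>1-\varepsilon$. Apply Propositions 4.4 and 5.2 with a vertical axis. By Lemma 4.2(c), there is $L$ such that $\eta^A$ has its first $n$-seed at a point $y$ with $|y|\le L$, with probability at least $\theta(A)-\varepsilon$. Ties are broken by a fixed rule. We may assume that the same holds for $\hat\eta^{A'}$, with a point $y'$ and probability at least $\theta(A')-\varepsilon$. Condition on $y$ and $y'$.

Let $j$ be the largest even integer with $t_j+L+1\le t/2$. Put $s_1=t(y)+t_j$ and $s_2=t(y')+t_j$. The gap $t-s_1-s_2$ is at least $2$ and is bounded uniformly in $t$.

Fix $J\ge1$. For $m=2,4,\dots,2J$, consider the spatial box of radius $r+L$ centred at $2mMu$. By (5.1) and (5.2), for large $t$ this box meets both $\eta^A_{s_1}$ and $\hat\eta^{A'}_{s_2}$ with probability at least $1-2\varepsilon$. So, with probability at least $1-4\varepsilon$, at least $J/2$ of the boxes meet both sets.

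Within each such box, an open path joins the two sets across the gap with a probability bounded away from zero, uniformly in $J$ and $t$. Each box lies within interaction range of a bounded number of the others. A fixed proportion of these trials can therefore be chosen independent. Letting $t\to\infty$ and then $J\to\infty$, we obtain
$$\liminf_{t\to\infty}P(\eta_t^A\cap A'\ne\emptyset)\ge(\theta(A)-\varepsilon)(\theta(A')-\varepsilon)(1-4\varepsilon).$$
This proves (6.1) for finite $A$.

If $A$ is infinite, it contains arbitrarily many well-separated individuals. By Lemma 1.1 and parts (a) and (b) of Lemma 4.2, it has finite subsets with survival probability arbitrarily close to one. Then (6.1) follows by attractiveness. ∎
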